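\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[textwidth=160mm,textheight=238mm,centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\Hi}{\mathcal H}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Dimension jump for percolation in hyperbolic spaces]{Exponential decay and dimension jump for percolation in hyperbolic spaces}
\author{Claude}
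\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Poisson Boolean model on a rank one symmetric space of noncompact type at every intensity below the uniqueness threshold. We show that connection probabilities decay exponentially, that every end of a cluster converges to a single boundary point, and that the limit set of every infinite cluster has Hausdorff dimension equal to the volume entropy minus the decay rate. This dimension jumps at the uniqueness threshold, except in the hyperbolic plane. Like Sakamoto, we consider a cluster together with a boundary point.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Percolation on a negatively curved space typically has a phase with infinitely many infinite clusters, which ends at the \emph{uniqueness threshold} $p_u$. The large scale shape of a cluster $\C$ is recorded by its \emph{limit set} $\Lambda(\C)$, the set of its accumulation points in the boundary. In the hyperbolic plane this phase is well understood through planar duality \cite{BS01,Lal,Ty07}. In particular, Lalley \cite{Lal} found a formula for the Hausdorff dimension of the limit sets in planar tessellations, and proved that it increases continuously to the dimension of the boundary as $p\uparrow p_u$.

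In higher dimensions, the known results stop at thresholds which may be smaller than $p_u$. Hutchcroft \cite{Hu19} proved that the two-point function of a nonamenable quasi-transitive hyperbolic graph is a bounded operator on $\ell^2$ slightly above the critical point, and this gives exponential decay in that range. Czajkowski \cite{Cz} considered graphs in $\HH^d$ and the threshold above which a given boundary point can belong to the limit set of a cluster. He showed that below this threshold all clusters are \emph{thin-ended}, meaning that each end converges to a single boundary point. These results leave two problems open.

The first is whether there is a further phase below the uniqueness threshold, in which connections decay slowly, or ends are thick, or limit sets fill the boundary. The second is whether Lalley's continuity at $p_u$ survives in higher dimensions. Hutchcroft and Pan \cite{HP2} found a jump of the dimension at $p_u$ on the product of a tree with $\mathbb Z^d$, but to our knowledge no jump has been established in a Gromov hyperbolic space. We solve both problems for the Boolean model, in every dimension and for every radius.

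\subsection{The Boolean model}
Let $X$ be a rank one symmetric space of noncompact type, normalized to have maximal sectional curvature $-1$, and let $Q$ be its volume entropy. With respect to the visual metric $e^{-(\xi|\xi')}$, the boundary $\partial X$ has Hausdorff dimension $Q$. The main example is $X=\HH^d$, where $Q=d-1$.

Fix $r>0$, and let $\omega$ be a Poisson point process on $X$ with intensity measure $\lambda\vol$. The \emph{occupied set} is the union of the closed balls of radius $r$ centered at the points of $\omega$. Two points are \emph{adjacent} if their distance is at most $2r$. The components of the resulting graph on $\omega$ are called \emph{clusters}, and they correspond to the components of the occupied set. Let $\lambda_u$ be the infimum of the intensities at which there is almost surely exactly one infinite cluster. Uniqueness holds for every $\lambda>\lambda_u$ \cite{Ty09}.

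Let $\tau_\lambda(R)$ be the probability that two given points at distance $R$ lie in the same occupied component. The \emph{decay rate}
\[
\alpha(\lambda)=\lim_{R\to\infty}-\frac1R\log\tau_\lambda(R)
\]
exists, and $\tau_\lambda(R)\le e^{-\alpha(\lambda)R}$ (Lemma \ref{rate}). Our first result rules out the intermediate phase.

\begin{theorem}\label{mainA}
Let $\lambda<\lambda_u$. Then $\alpha(\lambda)>0$, and almost surely every infinite cluster is thin-ended. Moreover, any given point of $\partial X$ almost surely belongs to the limit set of no cluster.
\end{theorem}

The decay rate also determines the size of the limit sets.

\begin{theorem}\label{mainB}
Let $\lambda<\lambda_u$. Almost surely, every infinite cluster $\C$ satisfies
\[
\dim\Lambda(\C)=Q-\alpha(\lambda),
\]
where $\dim$ is either the Hausdorff dimension or the box dimension.
\end{theorem}

In $\HH^2$ there is a unique infinite cluster at $\lambda_u$ \cite{Ty07}. Since $\alpha$ is left continuous, the dimension then tends to $Q$ as $\lambda\uparrow\lambda_u$. The plane is the only space where this happens.

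\begin{theorem}\label{mainC}
Assume that $\dim X\ge3$. There is $\alpha_0>0$, depending only on $X$, such that for every $r>0$ we have $\lambda_u<\infty$ and
\[
\alpha_0\le\alpha(\lambda_u)=\lim_{\lambda\uparrow\lambda_u}\alpha(\lambda)\le Q/2 .
\]
Infinite clusters exist for all $\lambda$ close to $\lambda_u$. The dimension of their limit sets tends to a number in $[Q/2,\,Q-\alpha_0]$ as $\lambda\uparrow\lambda_u$, and it equals $Q$ for $\lambda>\lambda_u$.
\end{theorem}

\subsection{Cayley graphs}
Some isotropy is needed in Theorem \ref{mainA}. On the standard Cayley graph of the free product of a hyperbolic surface group with $\mathbb Z$ we have $p_u=1$, but for $p$ close to $1$ connections do not decay along the surface group (cf.\ \cite{LS}). On Cayley graphs we therefore prove less. The \emph{radial limit set} of a cluster $\C$ consists of the endpoints of those geodesic rays which have a bounded neighborhood containing infinitely many vertices of $\C$.

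\begin{theorem}\label{mainD}
Let $\Gamma$ be a nonelementary hyperbolic group whose boundary remains connected after the removal of any set of at most two points. Consider Bernoulli bond percolation on a Cayley graph of $\Gamma$ with exponential growth rate $Q_\Gamma$. Then $p_u<1$, and there is $\delta<Q_\Gamma$ such that almost surely the radial limit set of every infinite cluster has Hausdorff dimension at most $\delta$ if $p\le p_u$, and equal to $Q_\Gamma$ if $p>p_u$.
\end{theorem}

\subsection{Outline of the proof}
To compute dimensions of harmonic measures, Sakamoto \cite{Sa} extended the cluster relation of Gaboriau \cite{Ga} to pairs $(\omega,\xi)$ of a configuration and a boundary point. A property of the pair which is unchanged by rerooting inside the cluster can then be studied by ergodicity. Our argument involves similar pairs, but we take $\xi$ independent of $\omega$. The property we study is that the cluster has infinitely many points near some horosphere centered at $\xi$. If it has positive probability, then ergodicity and a counting argument force long-range order. Hence, below $\lambda_u$, each cluster meets each horoball at $\xi$ in a finite set.

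The main step is to deduce that a cluster cannot approach $\xi$ from outside a horoball either. A comparison between two intensities first bounds the number of its points near the horosphere. We then use the dilations fixing $\xi$. A path which avoids the horosphere is a path of the same model on a smaller horizontal scale. This lets us double the exponent of a horizontal decay estimate repeatedly, until it reaches a fixed positive value. Theorems \ref{mainA} and \ref{mainB} follow from the resulting estimate.

For the jump, we show that slow decay would give an equivariant choice of a cluster at each point of a lattice which changes only on a very sparse set. Seen from one of its points, such a set accumulates in the limit at no more than two boundary points, so it cannot separate the boundary. We can then remove it by successive smoothing, which produces a distinguished cluster and contradicts $\lambda<\lambda_u$.

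\subsection{Related works and open questions}
Several ingredients are adapted from earlier work. Hutchcroft and Pan \cite{HP1} introduced the strategy of applying the Burton--Keane argument \cite{BK} and sharpness relative to an amenable subgroup. Lemma \ref{compare} is a Poisson version of the stochastic comparison of Vanneuville \cite{Va}, and the path decomposition in Proposition \ref{boot} is of Simon--Lieb type. Lemmas \ref{regular} and \ref{noinv} are weak forms of theorems of Tim\'ar \cite{Ti} and of Lyons and Schramm \cite{LS}. The latter authors also introduced the use of property (T) at $p_u$, for which Theorem \ref{gap} is our substitute. The near hyperfiniteness of sparse factors of i.i.d.\ is due to Fr\k{a}czyk \cite{Fr}, and our smoothing is modeled on the threshold dynamics of Merriman, Bence and Osher. The bound $\alpha(\lambda_u)\le Q/2$ uses the tilted susceptibility of Hutchcroft \cite{Hu20}.

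By contrast with Theorem \ref{mainD}, the dimension of the harmonic measure of a cluster in a hyperbolic group is continuous across $p_u$ \cite{Sa2}. Our arguments do not answer the following questions.

\begin{question}
Does Theorem \ref{mainB} hold at $\lambda=\lambda_u$? Is $\alpha$ continuous on $(0,\lambda_u)$?
\end{question}

\begin{question}
Does Theorem \ref{mainD} hold for the full limit set? Do Theorems \ref{mainA}--\ref{mainC} hold for Poisson--Voronoi percolation?
\end{question}

\subsection{Organization of the paper}
Section 2 fixes coordinates and recalls the tools for Poisson processes. Section 3 shows that clusters are finite in horoballs, and Section 4 turns this into exponential estimates. Theorems \ref{mainA} and \ref{mainB} are proved in Section 5, and Theorems \ref{mainC} and \ref{mainD} in Section 6.

\section{Preliminaries}

\subsection{Horospherical coordinates}
The identity component $G$ of the isometry group of $X$ acts transitively on $\partial X$, and on the pairs of points at any given distance. Fix an arbitrary point $\infty\in\partial X$. The Iwasawa decomposition identifies $X$ with $N\times\mathbb R$ and $\partial X\setminus\{\infty\}$ with $N$, where $N$ is a connected nilpotent Lie group. For $\HH^d$ this is the upper half-space model with logarithmic height. We put $o=(e,0)$, write $t(x)$ for the \emph{height} of $x=(n,t)$, and say that $x$ lies \emph{over} $n$. We use the following standard facts.
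\begin{itemize}
\item The height is $1$-Lipschitz, the vertical lines are unit speed geodesics, and $d\vol=e^{-Qt}\,dn\,dt$.
\item The left translations by $N$ and the dilations $(n,t)\mapsto(\delta_sn,t+s)$ belong to $G$. Together they act transitively on $X$.
\item There is a proper left invariant metric on $N$, written $|n-n'|$, which $\delta_s$ multiplies by $e^s$. On bounded sets it is bi-Lipschitz to the visual metric. The closed ball $U_\ell$ of radius $\ell$ about $e$ has measure proportional to $\ell^Q$.
\end{itemize}
For $x,y\in X$, the \emph{horizontal distance} $|x-y|$ is the distance between their projections to $N$. We have
\begin{equation}\label{dist}
d(x,y)=2\log\max\{|x-y|,e^{t(x)},e^{t(y)}\}-t(x)-t(y)+O(1).
\end{equation}
In particular there is $c_0$ such that adjacent points of height at most $t$ are at horizontal distance at most $c_0e^t$.

\subsection{Connection probabilities}
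For a Borel set $W\subset X$ and $x\in X$, let $\C_W(x)$ be the component of $x$ in the graph on $(\omega\cap W)\cup\{x\}$. Let $T_W(x,y)$ be the probability that $x$ and $y$ are joined by a path whose interior vertices belong to $\omega\cap W$. We also write $\tau_\lambda(x,y)=\tau_\lambda(d(x,y))$.

We use the Harris inequality and the Mecke formula \cite{LP}, and the BK inequality for Poisson processes \cite{vdB}. The last one says that the probability that several increasing events are witnessed by disjoint finite subsets of $\omega$ is at most the product of their probabilities. Suppose that a self-avoiding path is cut at $k$ interior vertices into pieces of prescribed types. By the Mecke formula and the BK inequality, the expected number of possible tuples of cut points is at most $\lambda^k$ times the integral of the product of the probabilities of the pieces. We refer to this bound as \emph{cutting}.

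\begin{lemma}\label{rate}
The limit $\alpha(\lambda)$ exists and equals $\inf_{R>0}-R^{-1}\log\tau_\lambda(R)$. It is nonincreasing and left continuous in $\lambda$, and tends to $0$ as $\lambda\to\infty$. Moreover $\tau_\lambda\le T_X\le C\tau_\lambda$ for some $C=C(\lambda)$.
\end{lemma}

\begin{proof}
The Harris inequality gives $\tau_\lambda(R+R')\ge\tau_\lambda(R)\tau_\lambda(R')$, and $\tau_\lambda$ is bounded below on bounded intervals. Fekete's lemma gives the first claim. The function $\lambda\mapsto\tau_\lambda(R)$ increases to $1$, and it is left continuous because it is a supremum of probabilities of events in bounded regions. Exchanging two infima gives the left continuity of $\alpha$. The inequality $\tau_\lambda\le T_X$ is clear. For the other one, apply the Harris inequality with the events that $B(x,2r)$ and $B(y,2r)$ are entirely occupied.
\end{proof}

We fix a torsion-free cocompact lattice $\Gamma<G$, which exists by a theorem of Borel, and a bounded Borel fundamental domain $\Delta\subset X$. The configurations in the translates of $\Delta$ are i.i.d., so $\Gamma$ acts on the probability space as a Bernoulli shift. The action of $N$ is mixing as well.

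We use the mass transport principle for these two unimodular groups. For an equivariant transport between the points of $\omega$, the expected masses sent and received by the points in $\Delta$ (for $\Gamma$), or by the points over $U_1$ (for $N$), are equal. In particular, one cannot choose $\Gamma$-equivariantly a finite nonempty subset of $X$, or a finite nonempty subset of each cluster in some nonempty family of infinite clusters.

\section{Clusters Seen from a Boundary Point}

\subsection{Absence of long-range order}

\begin{definition}
An intensity $\lambda$ is \emph{regular} if almost surely, for all distinct clusters $\C,\C'$ and all $R$, only finitely many pairs $(x,x')\in\C\times\C'$ satisfy $d(x,x')\le R$.
\end{definition}

\begin{lemma}\label{regular}
All but countably many intensities are regular.
\end{lemma}

\begin{proof}
Fix a countable dense subset of $X$. If $\lambda$ is not regular, it contains two points $x,y$ which, with positive probability, are covered by distinct clusters having infinitely many pairs of points within some distance $R$. Add an independent Poisson process of any positive intensity. It joins each such pair with probability bounded below, and it does so independently for pairs which are far apart. So it almost surely joins the two clusters. Thus $\lambda$ is a discontinuity point of one of countably many monotone functions $\lambda\mapsto\tau_\lambda(x,y)$.
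\end{proof}

Let $\Hi_\lambda$ be the real Hilbert space of measurable fields $u$ which assign to $\omega$ a square summable function $u_\omega$ on the set of its clusters, with $\|u\|^2=\E\sum_\C u_\omega(\C)^2<\infty$. The group $\Gamma$ acts isometrically by $(gu)_\omega(\C)=u_{g^{-1}\omega}(g^{-1}\C)$. Let $\phi_\omega$ be the indicator of the cluster covering $o$, or zero if $o$ is vacant. Then
\begin{equation}\label{coef}
\langle g\phi,\phi\rangle=\tau_\lambda(o,go).
\end{equation}

\begin{lemma}\label{noinv}
If $\lambda<\lambda_u$ is regular, then $\Hi_\lambda$ has no nonzero invariant vector. Consequently $\inf_R\tau_\lambda(R)=0$ for every $\lambda<\lambda_u$.
\end{lemma}

\begin{proof}
Let $u\ne0$ be invariant. By ergodicity $u_\omega\neq0$ almost surely, and the clusters maximizing $|u_\omega|$ form an equivariant finite nonempty family $\mathcal F$. Its members are infinite, since the union of the finite ones is an equivariant finite set. Suppose that $\C$ is an infinite cluster with $\mathcal F\ne\{\C\}$. By regularity, the points of $\C$ closest to the union of $\mathcal F\setminus\{\C\}$ form a finite nonempty set, which contradicts mass transport. So there is exactly one infinite cluster, and $\lambda\ge\lambda_u$.

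If $\inf\tau_\lambda>0$, then by \eqref{coef} the closed convex hull of $\Gamma\phi$ does not contain $0$, and its element of least norm is invariant. This proves the second claim for regular $\lambda$. The general case follows by monotonicity.
\end{proof}

\subsection{Clusters in horoballs}
The next theorem shows that every cluster has a highest point. In other words, once the boundary point is given, each class of the rerooting relation has a canonical root.

\begin{theorem}\label{light}
Let $\lambda<\lambda_u$. Almost surely, every cluster has finitely many points in each horoball $\{t\ge-k\}$.
\end{theorem}

\begin{proof}
Fix an integer $k\ge1$ and put $\Sigma=\{|t|\le k\}$. Call a set \emph{heavy} if it has infinitely many points in $\Sigma$. The number of heavy clusters is $N$-invariant, hence almost surely constant.

Given a ball $B$, we can make $\omega\cap B$ connected by adding one uniform point in each cell of a fine finite partition of $B$. The law of the new configuration is absolutely continuous with respect to that of $\omega$. Applying this to a ball which meets all heavy clusters, we see that their number is $0$, $1$ or $\infty$.

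Suppose that it is $1$. Some point $x$ is covered by a heavy cluster with probability $c>0$, and this event is increasing. By the Harris inequality, $\tau_\lambda(x,nx)\ge c^2$ for all $n\in N$. Since $d(x,nx)$ takes every value in $[0,\infty)$, this contradicts Lemma \ref{noinv}.

Suppose that it is $\infty$. Choose a ball $B$ about $o$ which meets three heavy clusters with positive probability. After adding points as above, we see that the following event has some probability $q>0$: the set $\omega\cap B$ is connected, and it is adjacent to three distinct heavy components of $\omega\setminus B$. Let $Y_\ell$ be the set of points of $\omega\cap\Sigma$ over $U_\ell$. Given $M\ge1$, choose $\ell\ge1$ so that, with probability at least $q/2$, this event holds and each of the three components contains at least $M$ points of $Y_\ell$.

By \eqref{dist} we can choose at least $c\ell^Q$ elements $n\in U_\ell$ for which the balls $nB$ are disjoint, where $c>0$ depends only on $B$. Mark each point of $Y_{2\ell}$ independently with probability $1/M$. Call one of the chosen $n$ \emph{good} if $\omega\cap nB$ is connected and is adjacent to three components of $\omega\setminus nB$ which contain marked points. Each $n$ is good with probability at least $(q/2)(1-e^{-1})^3\ge q/8$.

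Contract $\omega\cap nB$ to a vertex for every good $n$. In each component of the resulting graph, take a minimal tree containing all of its marked points. Every leaf carries a mark, and every good $n$ gives a vertex of degree at least $3$. So there are no more good elements than marked points. Taking expectations gives $cq\ell^Q/8\le C\ell^Q/M$, with $C$ independent of $M$ and $\ell$. This is false for large $M$. Hence there are no heavy clusters, for any $k$.

It remains to exclude clusters whose height is unbounded above. Let $\Sigma'=\{s\le t\le s+2r\}$ with $s>k$. If such a cluster $\C$ meets $\Sigma$, then it meets both $\Sigma$ and $\Sigma'$ in finite nonempty sets. Send mass $(\#(\C\cap\Sigma)\,\#(\C\cap\Sigma'))^{-1}$ from each point of $\C\cap\Sigma$ to each point of $\C\cap\Sigma'$. Each point receives mass at most $1$, so the expected mass received over $U_1$ is $O(e^{-Qs})$. The expected mass sent does not depend on $s$, and it must therefore be zero.
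\end{proof}

The set $\C_X(x)$ is the union of $\{x\}$ and finitely many clusters, so the conclusion also holds for it.

\section{Exponential Estimates}

\subsection{Comparison of intensities}
In the following lemma, $\Psi$ and $\Psi_y$ are increasing measurable functions from locally finite subsets of $X$ to $[0,\infty]$. We assume that $\Psi(A)$ is the supremum of $\Psi$ over the finite subsets of $A$.

\begin{lemma}\label{compare}
Let $W\subset X$ be a Borel set and $0<\theta<1$. Assume that for every $y\in W$ the following hold:
\begin{itemize}
\item[(i)] $\Psi(A\cup A')\le\Psi(A)+\Psi_y(A')$ whenever $y\in A'$ and $d(y,A)\le2r$.
\item[(ii)] $\E_\lambda e^{-\Psi_y(\C_W(y))}\ge\theta$.
\end{itemize}
Then $\E_{\theta\lambda}e^{\Psi(\C_W(x))}\le1/\E_\lambda e^{-\Psi(\C_W(x))}$ for every $x$.
\end{lemma}

\begin{proof}
For a finite nonempty set $A$ and a Borel set $V\subset W$, let $\C_V(A)$ be the set of points connected to $A$ in the graph on $A\cup(\omega\cap V)$. Let $\C^k_V(A)$ consist of those within $k$ steps of $A$, and put $F(A,V)=\E_\lambda e^{-\Psi(\C_V(A))}$. By monotone convergence it suffices to prove that
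\[
\E_{\theta\lambda}e^{\Psi(\C_V^k(A))}\le 1/F(A,V)
\]
for all $k$, $A$ and $V$. We use induction on $k$. The case $k=0$ follows from the monotonicity of $\Psi$.

Let $V'=\{y\in V: d(y,A)\le2r\}$, $\zeta=\omega\cap V'$ and $f(\zeta)=F(A\cup\zeta,V\setminus V')$. Then $F(A,V)=\E_\lambda f$, which we may assume to be positive. Since $\C_V^{k+1}(A)=\C^k_{V\setminus V'}(A\cup\zeta)$, the induction hypothesis bounds the left hand side for $k+1$ by $\E_{\theta\lambda}[1/f]$. For $y\in V'$ we have
\[
\C_{V\setminus V'}(A\cup\zeta\cup\{y\})=\C_{V\setminus V'}(A\cup\zeta)\cup\C_{V\setminus V'}(y).
\]
So (i), (ii) and the Harris inequality give $f(\zeta\cup\{y\})\ge\theta f(\zeta)$. Since $f$ is decreasing, it is everywhere positive, and both $1/f$ and $\theta^{-\#\zeta}f$ are increasing. With $m=(1-\theta)\lambda\vol(V')$, the Harris inequality gives
\[
\E_{\theta\lambda}[1/f]\;\E_\lambda f=e^{-m}\,\E_{\theta\lambda}[1/f]\;\E_{\theta\lambda}[\theta^{-\#\zeta}f]\le e^{-m}\,\E_{\theta\lambda}[\theta^{-\#\zeta}]=1 .\qedhere
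\]
\end{proof}

From now on we write $D=\{t\le0\}$.

\begin{corollary}\label{moments}
Let $\lambda<\lambda_u$. Then $\alpha(\lambda)>0$. Moreover, for every $k>0$ there is $h>0$ such that
\[
\sup_{x\in D}\E_\lambda\exp\bigl(h\,\#(\C_D(x)\cap\{t\ge-k\})\bigr)<\infty .
\]
\end{corollary}

\begin{proof}
We apply Lemma \ref{compare} at an intensity $\lambda'\in(\lambda,\lambda_u)$, with $\theta=\lambda/\lambda'$. First take $W=X$ and
\[
\Psi(A)=h\bigl(\sup\nolimits_At\bigr)^+,\qquad\Psi_y(A)=2rh+h\bigl(\sup\nolimits_At-t(y)\bigr)^+ .
\]
Condition (i) holds because $t$ is $1$-Lipschitz. The variable $\sup_{\C_X(y)}t-t(y)$ is finite by Theorem \ref{light}, and its law does not depend on $y$. So (ii) holds for small $h>0$. It follows that $\tau_\lambda(R)\le\PP_\lambda(\sup_{\C_X(o)}t\ge R-r)\le Ce^{-hR}$.

Next take $W=D$ and $\Psi(A)=\Psi_y(A)=h\,\#(A\cap\{t\ge-k\})$. For $y\in D$ we have
\[
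\#(\C_D(y)\cap\{t\ge-k\})\le\#(\C_X(y)\cap\{t\ge t(y)-k\}).
\]
The right hand side is finite, and its law does not depend on $y$. So (ii) again holds for small $h>0$, and the supremum in the statement is at most $1/\theta$.
\end{proof}

\subsection{Horizontal decay}
Fix $\lambda<\lambda_u$ and put $b=\max\{2r,\log4\}$. We divide $D$ into the layers $\Sigma_j=\{-(j+1)b<t\le-jb\}$, $j\ge0$. Adjacent points of $D$ lie in equal or consecutive layers. For nonnegative kernels on $\Sigma_0$, define
\[
(F*F')(x,y)=\lambda\int_{\Sigma_0}F(x,z)F'(z,y)\,dz,\qquad
\|F\|_s=\sup_{x\in\Sigma_0}\lambda\int_{\Sigma_0}F(x,y)e^{s|x-y|}\,dy .
\]
Then $\|F*F'\|_s\le\|F\|_s\|F'\|_s$ and $\|F\|_{2s}^2\le\|F\|_0\|F\|_{4s}$ for $s\ge0$. If $W\supset\Sigma_0$, the Mecke formula gives
\begin{equation}\label{mecke}
\|T_W\|_s=\sup_{x\in\Sigma_0}\E\sum_{y\in\C_W(x)\cap\Sigma_0,\ y\ne x}e^{s|x-y|}.
\end{equation}
By Corollary \ref{moments}, $\chi:=\|T_D\|_0$ is finite.

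\begin{proposition}\label{boot}
There is $s_0>0$ such that $\|T_D\|_{s_0}\le\chi+1$.
\end{proposition}

\begin{proof}
We first note that $\epsilon(\ell):=\|T_D\one_{\{|x-y|>\ell\}}\|_0$ tends to $0$ as $\ell\to\infty$. Indeed, let $x\in\Sigma_0$. Moving $x$ to $o$, we see that the probability that $\C_D(x)\cap\Sigma_0$ reaches horizontal distance more than $\ell$ from $x$ is at most the probability that $\C_X(o)\cap\{t\ge-b\}$ does not lie over $U_\ell$. This tends to $0$ by Theorem \ref{light}. The second moment of $\#(\C_D(x)\cap\Sigma_0)$ is bounded, so the Cauchy--Schwarz inequality gives the claim.

For $m\ge1$ let $W_m=\Sigma_0\cup\dots\cup\Sigma_m$ and $T_m=T_{W_m}$. The horizontal radius of $\C_{W_m}(x)$ is at most $c_0\,\#\C_{W_m}(x)$. By Corollary \ref{moments} and \eqref{mecke}, we have $\|T_m\|_s\le\chi+1$ for all small $s>0$, depending on $m$. We will find $s_0$, independent of $m$, such that
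\begin{equation}\label{double}
s\le s_0\ \text{ and }\ \|T_m\|_s\le\chi+1\quad\Longrightarrow\quad\|T_m\|_{2s}\le\chi+1 .
\end{equation}
Starting from $s=2^{-j}s_0$ with $j$ large, we then get $\|T_m\|_{s_0}\le\chi+1$. The proposition follows as $m\to\infty$.

Let $\ell\ge1$ and $s\le1/(4\ell)$, and assume that $\|T_m\|_s\le\chi+1$. We use three kernels on $\Sigma_0$:
\begin{itemize}
\item $L=T_m\one_{\{|x-y|\le\ell\}}$.
\item $J=T_{W_m\setminus\Sigma_0}$.
\item $K(x,y)$ is zero if $|x-y|\le\ell$. Otherwise it is the probability that $x$ and $y$ are joined by a path through $W_m$ whose interior vertices in $\Sigma_0$ are all within horizontal distance $\ell$ of $x$.
\end{itemize}

A path counted by $J$ is either a single edge, or it consists of an edge, a possibly trivial path in $W_m\setminus\Sigma_0$ between points of $\Sigma_1$, and another edge. The dilation by $b$ maps $\Sigma_1$ onto $\Sigma_0$ and $W_m\setminus\Sigma_0$ into $W_m$, and it multiplies horizontal distances by $e^b\ge4$. With $a=\lambda\vol(B(o,2r))e^{c_0}$, we therefore have
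\[
\|J\|_{4s}\le a+a^2(1+\|T_m\|_s)\le a+a^2(\chi+2).
\]
Cutting at the last interior vertex in $\Sigma_0$ gives $K\le J+L*J$. Since $\|L\|_{4s}\le e\chi$, we get $\|K\|_{4s}\le C_1$, where $C_1$ does not depend on $m$, $\ell$ or $s$. Also $\|K\|_0\le\epsilon(\ell)$. Hence
\[
\|K\|_{2s}\le u(\ell):=(C_1\epsilon(\ell))^{1/2}.
\]

Now take a path counted by $T_m$. Cut it successively at the first interior vertex in $\Sigma_0$ at horizontal distance more than $\ell$ from the preceding cut point, starting from $x$. This gives $T_m\le\sum_{k\ge0}K^{*k}*(L+K)$. If $u(\ell)<1$, we obtain
\[
\|T_m\|_{2s}\le\frac{\chi e^{2s\ell}+u(\ell)}{1-u(\ell)} .
\]
Choosing first $\ell$ large and then $s_0\le 1/(4\ell)$ small, we obtain \eqref{double}.
\end{proof}

Let $\C^-(x)=\C_{\{t\le t(x)\}}(x)$ be the cluster below $x$, and define its \emph{width} by
\[
w(x)=e^{-t(x)}\sup_{y\in\C^-(x)}|x-y| .
\]
The law of $w(x)$ does not depend on $x$.

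\begin{theorem}\label{width}
Let $\lambda<\lambda_u$. There are $c,C>0$ such that $\PP(w(o)>\ell)\le Ce^{-c\ell}$ for all $\ell\ge0$.
\end{theorem}

\begin{proof}
Consider a self-avoiding path in $D$ from $x_0=o$ to a point $y\in\Sigma_k$. For $j\le k$ let $y_j$ be its last vertex in $\Sigma_j$, and for $j<k$ let $x_{j+1}$ be the successor of $y_j$. Then $x_j\in\Sigma_j$, the part from $x_j$ to $y_j$ lies in $\{t\le-jb\}$, and $|y_j-x_{j+1}|\le c_04^{-j}$.

If $|o-y|>2\ell+2c_0$, then $|x_j-y_j|\ge2^{-j}\ell$ for some $j$. After the dilation by $jb$ this distance is at least $2^j\ell$. Put $a=\lambda\vol(B(o,2r))$. Cutting at $y_0,x_1,\dots,x_j,y_j$ and using Proposition \ref{boot}, we get
\[
\PP(w(o)>2\ell+2c_0)\le\sum_{j\ge0}\bigl(a(1+\chi)\bigr)^j(\chi+1)e^{-s_02^j\ell}.
\]
Here the $1$ in $1+\chi$ allows for $x_i=y_i$. For $\ell\ge1$ the sum is at most $Ce^{-s_0\ell}$.
\end{proof}

\section{The Dimension Formula}

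\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{mainA} and of the upper bound in Theorem \ref{mainB}]
We already know that $\alpha=\alpha(\lambda)>0$. By Theorem \ref{width} and the Mecke formula, almost surely $w(x)<\infty$ for all $x\in\omega$. Moreover, over each bounded subset of $N$ there are only finitely many $x\in\omega\cap D$ with $w(x)>t(x)^2$, because $\int_0^\infty e^{Qt-ct^2}dt<\infty$.

Let $\C$ be an infinite cluster. By Theorem \ref{light} it has a highest point $x$, and $\C=\C^-(x)$. So $\C$ lies over a bounded set and its height is bounded above. Thus $\infty\notin\Lambda(\C)$. Since $\infty$ was arbitrary, this proves the last assertion of Theorem \ref{mainA}.

Let $k$ be a large integer, and remove from $\C$ the finite nonempty set $\C\cap\{t>-k\}$. Finitely many components remain. Each of them has a highest point $x'$ and is contained in $\C^-(x')$. For large $k$ we have $w(x')\le t(x')^2$, so each component has horizontal diameter at most $2k^2e^{-k}$. Hence $\C$ is thin-ended.

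Each of these components meets the layer $\{-k-2r<t\le-k\}$. So $\Lambda(\C)$ is covered by sets of diameter at most $2k^2e^{-k}$, whose number is at most the number of points of $\C$ in this layer. Fix $z\in X$ and an integer $\ell$. Let $n_k$ be the number of points of the layer which lie over $U_\ell$ and belong to the cluster covering $z$. By the Mecke formula and Lemma \ref{rate}, $\E n_k\le Ce^{(Q-\alpha)k}$. By the Borel--Cantelli lemma, $n_k\le k^2e^{(Q-\alpha)k}$ for all large $k$. Letting $\ell$ vary, and $z$ range over a countable dense set, we conclude that the upper box dimension of every $\Lambda(\C)$ is at most $Q-\alpha$.
\end{proof}

\subsection{The lower bound}
Here $\dim$ is the Hausdorff dimension. We first prove the bound with positive probability, at any intensity.

\begin{lemma}\label{positive}
Let $0<\delta<Q-\alpha(\lambda)$. There is $q>0$ such that, for every $y\in X$, the limit set of $\C_{\{t\le t(y)-r\}}(y)$ has dimension at least $\delta$ with probability at least $q$.
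\end{lemma}

\begin{proof}
Let $E$ be the event that $o$ and $(e,-R)$ lie in the same occupied component for the configuration $\omega\cap B(o,R')$, where the ball is closed. We can choose $R$ and then $R'$ so that $\PP(E)=e^{-\gamma R}$ with $\gamma+\delta<Q$. Let $E(n,i)$ be the image of $E$ under the translation and dilation taking $o$ to $(n,-iR)$. The sets
\[
F_k=\{n\in U_1: E(n,i)\text{ holds for }0\le i<k\}
\]
are compact and decreasing. The probability $a_k=\PP(n\in F_k)$ does not depend on $n\in U_1$, and the Harris inequality gives $a_k\ge e^{-\gamma Rj}a_{k-j}$ for $j\le k$.

By \eqref{dist}, the distance between $(n,-iR)$ and $(n',-i'R)$ is at least $\log|n-n'|+i'R-O(1)$. So there is an integer $0\le j\le R^{-1}\log(1/|n-n'|)+C$ such that the family $(E(n,i))_{i\ge0}$ is independent of the family $(E(n',i'))_{i'\ge j}$. Replacing $j$ by $\min\{j,k\}$, we get
\[
\PP(n,n'\in F_k)\le a_ka_{k-j}\le Ca_k^2|n-n'|^{-\gamma}.
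\]
The measures $m_k=a_k^{-1}\one_{F_k}dn$ have constant expected mass. Since $\gamma+\delta<Q$, their energies $\iint|n-n'|^{-\delta}dm_k\,dm_k$ have bounded expectation, and so do the squares of their masses. By the Paley--Zygmund and Markov inequalities, with positive probability there are infinitely many $k$ for which the mass is at least $c$ and the energy is at most $C$. A weak limit is then a nonzero measure of finite energy on $F=\bigcap_kF_k$. Hence the increasing event $\{\dim F\ge\delta\}$ has positive probability.

By homogeneity we may take $y=(e,R'+r)$. All the events $E(n,i)$ use only points in $\{t\le R'\}$. The event that every point of $U_1\times\{0\}$ is within distance $r$ of $\C_{\{t\le R'\}}(y)$ is increasing and has positive probability. On this event $F$ is contained in the limit set of $\C_{\{t\le R'\}}(y)$. The Harris inequality completes the proof.
\end{proof}

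\begin{proof}[Proof of the lower bound in Theorem \ref{mainB}]
Let $0<\delta<Q-\alpha(\lambda)$, fix $z\in X$, and let $\C$ be the cluster covering $z$, if there is one. Let $\mathcal F_k$ be the $\sigma$-field generated by $\omega_k=\omega\cap\{t>-kr\}$. Let $H_k\in\mathcal F_k$ be the event that $z$ is covered by a cluster of $\omega_k$ which contains a point $y$ with $t(y)\le-kr+r$. The configuration in $\{t\le-kr\}$ is independent of $\mathcal F_k$. So Lemma \ref{positive} gives
\[
\PP(\dim\Lambda(\C)\ge\delta\mid\mathcal F_k)\ge q\quad\text{on }H_k .
\]
If $\C$ is infinite, its height is unbounded below by Theorem \ref{light}. Take paths from a point covering $z$ to arbitrarily low points, and stop each at its lowest vertex. This shows that $H_k$ holds for infinitely many $k$. By L\'evy's zero-one law, $\dim\Lambda(\C)\ge\delta$ almost surely on the event that $\C$ is infinite. Now let $z$ range over a countable dense set and let $\delta\uparrow Q-\alpha(\lambda)$.
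\end{proof}

\section{The Jump at the Uniqueness Threshold}

In this section $\Gamma$ satisfies the assumption of Theorem \ref{mainD}. This includes our lattice when $\dim X\ge3$, because its boundary is a sphere of dimension at least $2$. Fix a finite symmetric generating set $S$ with $1\notin S$. Let $(Z_k)$ be the lazy simple random walk on the Cayley graph, started at $1$ and independent of everything else.

\subsection{Sparse factors of i.i.d.}
A \emph{factor} subset or partition of $\Gamma$ is an equivariant measurable function of independent fair signs $(\sigma_i)_{i\in I}$, where $I=\Gamma\times\mathbb N$. Both of our percolation models can be generated equivariantly from these signs. The \emph{density} of a factor subset $B$ is $\PP(1\in B)$. The following is a version of the theorem of Fr\k{a}czyk \cite{Fr}, and we include a short proof of the form we need.

\begin{lemma}\label{sparse}
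Let $B$ be a factor subset of density $e^{-L}$ with $L\ge1$, such that the event $\{1\in B\}$ depends on finitely many signs. There is a jointly invariant random partition of $B$ into finite classes such that, for every $g\in\Gamma$,
\[
\PP(g\in B\text{ and }g\text{ is not in the class of }1\mid1\in B)\le18/\sqrt L .
\]
\end{lemma}

\begin{proof}
Order $I$ by independent uniform labels, and condition on this order. For a nonempty event $A$ depending on finitely many signs, define on $A$
\[
b^A_i=\E[\sigma_i\mid A,\ (\sigma_j)_{j\prec i}].
\]
The vector $b^A\in\ell^2(I)$ is supported on the coordinates on which $A$ depends. For $A'\subset A$, the chain rule for relative entropy and Pinsker's inequality give
\begin{equation}\label{pinsker}
\E\bigl[\|b^{A'}-b^A\|^2\bigm|A'\bigr]\le2\log\bigl(\PP(A)/\PP(A')\bigr).
\end{equation}
Put $A_g=\{g\in B\}$ and $b^g=b^{A_g}$. On $A_1$ we have
\[
L=\sum_i\log(1+\sigma_ib^1_i)\le\|b^1\|^2+\sum_i(\sigma_i-b^1_i)b^1_i ,
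\]
and in particular $b^1\neq0$. Given $A_1$, the last sum has orthogonal terms. Its second moment is at most $\E[\|b^1\|^2\mid A_1]$, which is at most $2L$ by \eqref{pinsker}. Hence $\PP(\|b^1\|^2<L/2\mid A_1)\le8/L$. Applying \eqref{pinsker} twice with $A'=A_1\cap A_g$, and writing $u=\PP(A_g\mid A_1)$, we also get
\[
\E\bigl[\|b^1-b^g\|^2\one_{A_g}\bigm|A_1\bigr]\le8u\log(1/u)\le3 .
\]

For $g\in B$ define a probability vector by $m_g(i)=(b^g_i)^2/\|b^g\|^2$. Then $\|m_1-m_g\|_1\le4\|b^1-b^g\|/\|b^1\|$. Take independent standard exponential variables $(e_i)_{i\in I}$, and let $z(g)$ be the index minimizing $e_i/m_g(i)$. Given the vectors, the probability that $z(1)=z(g)$ is at least
\[
\frac{\sum_i\min\{m_1(i),m_g(i)\}}{\sum_i\max\{m_1(i),m_g(i)\}}\ge1-\|m_1-m_g\|_1 .
\]
We partition $B$ into the fibers of $z$. They are finite, because each sign affects only finitely many of the events $A_g$. The probability in the statement is at most $8/L+4\sqrt{6/L}\le18/\sqrt L$.
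\end{proof}

We say that $A\subset\Gamma$ is \emph{$(\epsilon,M)$-thin at $x$} if it is covered by a set of at most $M$ points and two further sets, in each of which all pairs $a,a'$ have Gromov product $(a|a')_x\ge1/\epsilon$. We use the hyperbolic form of the ``magic lemma'' of Benjamini and Schramm.

\begin{theorem}[Section 4 in \cite{Hu19}]\label{magic}
For every $\epsilon>0$ there is $M$ such that every finite set $A\subset\Gamma$ is $(\epsilon,M)$-thin at all but at most $\epsilon\,\#A$ of its points.
\end{theorem}

In \cite{Hu19} the two sets are the preimages of half-spaces far from $x$, under a rough similarity onto a convex subset of a real hyperbolic space. Two points in such a half-space have large Gromov product at $x$, which gives the statement above.

\begin{lemma}\label{two}
Let $B_n$ be factor subsets with positive densities $\beta_n\to0$. Assume that the law of $B_n$ given $1\in B_n$ converges weakly to the law of a random set $B_\infty$. Then $B_\infty$ almost surely has at most two accumulation points in $\partial\Gamma$.
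\end{lemma}

\begin{proof}
Changing $\{1\in B_n\}$ on an event of probability $o(\beta_n)$, we may assume that it depends on finitely many signs. By Lemma \ref{sparse}, the conditional law of the class of $1$ also converges to the law of $B_\infty$. By Theorem \ref{magic} and mass transport, this class is $(\epsilon,M)$-thin at $1$ with conditional probability at least $1-\epsilon$. This is a closed condition on subsets of $\Gamma$, so $B_\infty$ satisfies it with probability at least $1-\epsilon$. A set with three accumulation points fails the condition for all small $\epsilon$, whatever $M$ is.
\end{proof}

The \emph{interface} of a partition of $\Gamma$ is the set of vertices with a neighbor in another class. For a factor partition, let $\beta$ be the density of its interface, and let $q_k$ be the probability that $Z_0$ and $Z_k$ lie in different classes.

\begin{proposition}\label{sublinear}
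For every $\eta>0$ there are $k_0$ and $\beta_1>0$ such that every factor partition with $\beta\le\beta_1$ satisfies $q_k\le\eta k\beta$ for some $1\le k\le k_0$.
\end{proposition}

\begin{proof}
Otherwise there are factor partitions with $0<\beta_n\to0$ such that the $n$th one has $q_k>\eta k\beta_n$ for all $k\le n$. Passing to a subsequence, we may assume that their interfaces $B_n$ converge to $B_\infty$ as in Lemma \ref{two}.

Extend the walk to negative times by an independent copy. Let $D_{i,j}(B)$ be the event that no path in $\Gamma\setminus B$ joins $Z_{-i}$ to $Z_j$. If $Z_0$ and $Z_k$ lie in different classes, then every path between them meets the interface. In particular the walk visits it at some time $i\le k$. Rerooting at $Z_i$, we get
\[
\eta k\le\sum_{i=0}^k\PP\bigl(D_{i,k-i}(B_n)\bigm|1\in B_n\bigr)\qquad(k\le n).
\]
For a fixed walk, $D_{i,j}(B)$ is a closed condition on $B$. Hence $\eta k\le\sum_{i=0}^k\PP(D_{i,k-i}(B_\infty))$ for every $k$.

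Let $\xi\in\partial\Gamma$ be a point at which $B_\infty$ does not accumulate. Geodesics between vertices close to $\xi$ stay close to $\xi$. So all vertices close enough to $\xi$ lie in a single component of $\Gamma\setminus B_\infty$, and this component is a locally constant function of $\xi$. By Lemma \ref{two} and the assumption on $\partial\Gamma$, it is constant. The two halves of the walk converge to boundary points with nonatomic laws \cite{Ka}, independently of $B_\infty$. So both eventually stay in this component. Thus $\PP(D_{i,j}(B_\infty))\to0$ as $\min\{i,j\}\to\infty$, and the last sum is $o(k)$. This is a contradiction.
\end{proof}

\subsection{A uniform spectral gap}
For an isometric linear action of $\Gamma$ on a Hilbert space, let $P$ be the Markov operator of the lazy walk, so that $0\le P\le1$. Put
\[
\En(u)=\sum_{s\in S}\|su-u\|^2=4\,\#S\,\langle(1-P)u,u\rangle .
\]
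Since $\Gamma$ is nonamenable, there is $\kappa$ such that $\|u\|^2\le\kappa\En(u)$ in every multiple of the regular representation. The functions of mean zero on a Bernoulli shift embed in such a multiple. So $\Var\psi\le\kappa\En(\psi)$ for every square integrable function $\psi$ of the signs.

\begin{theorem}\label{gap}
There is $\epsilon_0>0$, depending only on $(\Gamma,S)$, such that $\En(u)\ge\epsilon_0\|u\|^2$ for every regular $\lambda<\lambda_u$ and every $u\in\Hi_\lambda$.
\end{theorem}

\begin{proof}
All constants in this proof depend only on $(\Gamma,S)$. For $u\in\Hi_\lambda$ we write $u_g=(gu)_\omega$, and $|u_g|$ for its $\ell^2$ norm. A \emph{labeling} is an equivariant measurable choice of a cluster $f(g)$ for each $g\in\Gamma$. Its fibers form a factor partition, and $\beta(f)$ denotes the density of the interface.

\emph{Step 1: a unit vector $u$ with small energy $\En(u)=\epsilon$ gives a labeling with $\beta(f)\le C\epsilon$.}
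Taking absolute values, we may assume that $u\ge0$. The random variable $|u_1|$ has second moment $1$ and energy at most $\epsilon$. So its variance is at most $\kappa\epsilon$, and $\PP(|u_1|<1/2)\le C\epsilon$. Define $v\in\Hi_\lambda$ by $v_1=u_1/|u_1|$, taking the indicator of some cluster where $u_1=0$. When $|u_1|\ge1/2$ we have $|v_1-v_s|\le4|u_1-u_s|$. Hence $\En(v)\le C\epsilon$.

Let $\Hi'$ be defined like $\Hi_\lambda$, with ordered pairs of distinct clusters in place of clusters. The vector $\Phi(\C,\C')=v_1(\C)v_1(\C')$ of $\Hi'$ has energy at most $4\En(v)$. Let $A(\C,\C')$ be the set of $g\in\Gamma$ such that $g\Delta$ contains a point of $\C$ closest to $\C'$. By regularity it is finite and nonempty. Multiplication by $(\#A)^{-1/2}\one_{\{g\in A\}}$ therefore embeds $\Hi'$ isometrically and equivariantly in $\ell^2(\Gamma)\otimes\Hi'$, which is a multiple of the regular representation. Consequently
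\[
\E\Bigl[1-\max_\C v_1(\C)^2\Bigr]\le\E\Bigl[1-\sum_\C v_1(\C)^4\Bigr]=\|\Phi\|^2\le C\epsilon .
\]
Let $f(1)$ be a cluster maximizing $v_1$, and extend $f$ equivariantly. If $f(1)\ne f(s)$, then $\max v_1^2\le3/4$, or $\max v_s^2\le3/4$, or $|v_1-v_s|\ge1/3$. Each of these events has probability at most $C\epsilon$.

\emph{Step 2: there are $\beta_0>0$ and $V$ such that every labeling with $\beta(f)\le\beta_0$ can be replaced by a labeling $f'$ with}
\[
\beta(f')\le\beta(f)/2,\qquad\PP(f'(1)\ne f(1))\le V\beta(f).
\]
Let $\eta>0$ be a small constant, fixed below, and take $k_0,\beta_1$ from Proposition \ref{sublinear}. Let $V$ be the size of a ball of radius $k_0$ in $\Gamma$, and put $\beta_0=\min\{\beta_1,1/(2V)\}$. Choose $k\le k_0$ with $q_k\le\eta k\beta(f)$.

Let $v\in\Hi_\lambda$ now be the indicator of $f(1)$, and put $u=P^kv$. Thus $u_g$ is the law of $f(gZ_k)$ given $\omega$. We have $\langle(1-P^k)v,v\rangle=q_k$, and $k(1-x)x^{2k}\le1-x^k$ on $[0,1]$. The spectral theorem gives
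\[
\En(u)\le4\,\#S\,q_k/k\le4\,\#S\,\eta\,\beta(f).
\]
Let $f'(g)$ be the cluster to which $u_g$ gives mass more than $1/2$ if there is one, and let $f'(g)=f(g)$ otherwise. Put $\psi_g=1-\max_\C u_g(\C)$, so that $\En(\psi_1)\le\En(u)$.

Unless the interface of $f$ meets the ball of radius $k_0$ about $1$, we have $f'(1)=f(1)$ and $\psi_1=0$. The exceptional event has probability at most $V\beta(f)\le1/2$. Hence $(\E\psi_1)^2\le\E\psi_1^2/2$, and
\[
\E\psi_1^2\le2\Var\psi_1\le2\kappa\En(u).
\]
If $f'(1)\ne f'(s)$, then one of $\psi_1$, $\psi_s$ and $|u_1-u_s|$ is at least $1/3$. Therefore
\[
\beta(f')\le\bigl(18\kappa(\#S+1)+9\bigr)\En(u).
\]
This is at most $\beta(f)/2$ for a suitable choice of $\eta$.

\emph{Step 3: conclusion.}
Suppose that a unit vector has small enough energy. Step 1 gives a labeling with $\beta(f)\le\beta_0$, and we apply Step 2 repeatedly. By the Borel--Cantelli lemma each label changes only finitely often. The limit labeling has empty interface, so it is constant on $\Gamma$. The indicator of its value is a nonzero invariant vector, which contradicts Lemma \ref{noinv}.
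\end{proof}

\subsection{The dimension jump}

\begin{proof}[Proof of Theorem \ref{mainC}]
Let $\lambda<\lambda_u$ be regular, and put $c=\epsilon_0/(4\,\#S)$ and $R_S=\max_{s\in S}d(o,so)$. By Theorem \ref{gap} and \eqref{coef},
\[
\E\,\tau_\lambda(o,Z_ko)=\langle P^k\phi,\phi\rangle\le e^{-ck}.
\]
For every $\alpha'>\alpha(\lambda)$ there is $c'>0$ such that $\tau_\lambda(R)\ge c'e^{-\alpha'R}$ for all $R\ge0$. Since $d(o,Z_ko)\le kR_S$, we obtain $\alpha(\lambda)\ge\alpha_0:=c/R_S$. This constant does not depend on $r$. By Lemmas \ref{rate} and \ref{regular}, $\lambda_u$ is finite and the bound holds for all $\lambda\le\lambda_u$.

Next suppose that $\alpha=\alpha(\lambda)>Q/2$ for some $\lambda$. By Lemma \ref{rate} and \eqref{dist},
\[
\tilde\chi(\lambda):=\int_XT_X(o,y)e^{Qt(y)/2}dy\le C\int_{\mathbb R}e^{-(\alpha-Q/2)|t|}dt<\infty .
\]
Add an independent Poisson process of intensity $\epsilon$, and cut paths at the new points. The weight $e^{Q(t(y)-t(x))/2}$ is multiplicative along a path and is invariant under translations and dilations. Hence
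\[
\tilde\chi(\lambda+\epsilon)\le\sum_{k\ge0}\epsilon^k\tilde\chi(\lambda)^{k+1},
\]
which is finite for small $\epsilon$. It follows that $\inf\tau_{\lambda+\epsilon}=0$. Uniqueness implies $\inf\tau>0$ by the Harris inequality, so $\lambda+\epsilon\le\lambda_u$. Thus $\alpha(\lambda_u)\le Q/2$.

By left continuity, $\alpha(\lambda)<Q$ for $\lambda$ close to $\lambda_u$. Infinite clusters then exist by Lemma \ref{positive}, and Theorem \ref{mainB} gives the limit of the dimension from the left.

Finally let $\lambda>\lambda_u$. The probability that the infinite cluster meets $B(x,k)$ does not depend on $x$ and tends to $1$ as $k\to\infty$. Taking $x$ at distance $2k$ from $o$ along a geodesic ray, we see that any given boundary point almost surely belongs to the limit set. Since the limit set is closed, it equals $\partial X$.
\end{proof}

For Cayley graphs we need one more result, due to Coulon, Dougall, Schapira and Tapie. We state the special case that we use.

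\begin{theorem}[\cite{CDST}]\label{twisted}
Let $\pi$ be an isometric representation of a nonelementary hyperbolic group $\Gamma$ on a real $L^2$ space which preserves nonnegative functions. If $\pi$ does not have almost invariant vectors, then there is $0<\delta<Q_\Gamma$ such that the finite partial sums of $\sum_ge^{-\delta|g|}\pi(g)$ are bounded in norm.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainD}]
The proofs of Lemma \ref{regular}, of the first part of Lemma \ref{noinv}, and of Theorem \ref{gap} apply to bond percolation, with edges added in place of points and with $\Delta=\{1\}$. Choose regular parameters $p_j\uparrow p_u$. By Theorem \ref{gap}, the representation $\bigoplus_j\Hi_{p_j}$ has no almost invariant vectors. Theorem \ref{twisted} and \eqref{coef} give $\delta<Q_\Gamma$ such that $\sum_ge^{-\delta|g|}\tau_{p_j}(1,g)$ is bounded in $j$. By left continuity the sum is finite at $p_u$. It diverges at $p=1$, so $p_u<1$.

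For $p\le p_u$, almost surely every cluster satisfies $\sum_{g\in\C}e^{-\delta|g|}<\infty$. The endpoints of the rays from $1$ which pass within distance $R$ of $g$ form a set of diameter at most $C_Re^{-|g|}$. Every radial limit point lies in infinitely many of these sets for some integer $R$. So the radial limit set has dimension at most $\delta$.

For $p>p_u$ there is a unique infinite cluster \cite{LS}. By Fatou's lemma, any given ray meets it infinitely often with probability at least $\PP_p(1\text{ lies in the infinite cluster})>0$. By Fubini's theorem, with positive probability its radial limit set has positive $Q_\Gamma$-dimensional Hausdorff measure, this measure being finite and nonzero on $\partial\Gamma$ \cite{Co}. The dimension is an invariant function of the configuration, so by ergodicity it equals $Q_\Gamma$ almost surely.
\end{proof}

\begin{thebibliography}{CDST25}
\bibitem[BS01]{BS01} I. Benjamini and O. Schramm, \emph{Percolation in the hyperbolic plane}, J. Amer. Math. Soc. 14 (2001).
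\bibitem[vdB96]{vdB} J. van den Berg, \emph{A note on disjoint-occurrence inequalities for marked Poisson point processes}, J. Appl. Probab. 33 (1996).
\bibitem[BK89]{BK} R. M. Burton and M. Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. 121 (1989).
\bibitem[Coo93]{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).
\bibitem[CDST25]{CDST} R. Coulon, R. Dougall, B. Schapira and S. Tapie, \emph{Twisted Patterson--Sullivan measures and applications to amenability and coverings}, Mem. Amer. Math. Soc. (2025).
\bibitem[Cza23]{Cz} J. Czajkowski, \emph{Thin-ended clusters in percolation in $\mathbb H^d$}, Adv. in Appl. Probab. 55 (2023).
\bibitem[Fr\k{a}25]{Fr} M. Fr\k{a}czyk, \emph{Infinitesimal containment and sparse factors of iid}, arXiv:2512.09301.
\bibitem[Gab05]{Ga} D. Gaboriau, \emph{Invariant percolation and harmonic Dirichlet functions}, Geom. Funct. Anal. 15 (2005).
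\bibitem[Hut19]{Hu19} T. Hutchcroft, \emph{Percolation on hyperbolic graphs}, Geom. Funct. Anal. 29 (2019).
\bibitem[Hut20]{Hu20} T. Hutchcroft, \emph{Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs}, J. Amer. Math. Soc. 33 (2020).
\bibitem[HP24a]{HP1} T. Hutchcroft and M. Pan, \emph{Percolation at the uniqueness threshold via subgroup relativization}, arXiv:2409.12283.
\bibitem[HP24b]{HP2} T. Hutchcroft and M. Pan, \emph{Dimension jump at the uniqueness threshold for percolation in $\infty+d$ dimensions}, arXiv preprint, 2024.
\bibitem[Kai00]{Ka} V. A. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000).
\bibitem[Lal01]{Lal} S. P. Lalley, \emph{Percolation clusters in hyperbolic tessellations}, Geom. Funct. Anal. 11 (2001).
\bibitem[LP18]{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2018.
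\bibitem[LS99]{LS} R. Lyons and O. Schramm, \emph{Indistinguishability of percolation clusters}, Ann. Probab. 27 (1999).
\bibitem[Sak24]{Sa} K. Sakamoto, \emph{Dimension formula for harmonic measures in invariant random graphs on Gromov hyperbolic spaces}, arXiv preprint, 2024.
\bibitem[Sak26]{Sa2} K. Sakamoto, \emph{Continuity for random walks in hyperbolic percolation: drift, entropy, and dimension}, arXiv:2609.08519.
\bibitem[Tim06]{Ti} \'A. Tim\'ar, \emph{Neighboring clusters in Bernoulli percolation}, Ann. Probab. 34 (2006).
\bibitem[Tyk07]{Ty07} J. Tykesson, \emph{The number of unbounded components in the Poisson Boolean model of continuum percolation in hyperbolic space}, Electron. J. Probab. 12 (2007).
\bibitem[Tyk09]{Ty09} J. Tykesson, \emph{Continuum percolation at and above the uniqueness threshold on homogeneous spaces}, J. Theoret. Probab. 22 (2009).
\bibitem[Van25]{Va} H. Vanneuville, \emph{Exponential decay of the volume for Bernoulli percolation via stochastic comparison}, Ann. H. Lebesgue 8 (2025).
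\end{thebibliography}
\end{document}
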